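\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prob}[theorem]{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathbb A}
\newcommand{\BB}{\mathbb B}
\newcommand{\dd}{\mathsf d}
\newcommand{\KK}{\mathsf K}
\newcommand{\len}{\operatorname{len}}
\newcommand{\eps}{\epsilon}
\newcommand{\wt}{\widetilde}

\title{Convergence of the exponential metric of the log-correlated Gaussian field in the super-supercritical phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the exponential metric of the log-correlated Gaussian field on $\R^d$, normalized by the median distance across an annulus, converges in probability for every $d\ge2$ and every $\xi>0$. This covers the super-supercritical phase found by Ding, Gwynne and Zhuang, in which the set-to-set distance exponent is negative, and solves their problem of constructing a metric in that phase. We describe the singular points in terms of thickness, and show that the point-to-point exponent is the positive part of the set-to-set exponent. Contrary to what was conjectured, any two non-singular points are joined by a geodesic of finite length. The main ingredient is a gluing estimate which needs neither planarity nor any control of distances between typical points.
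\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The exponential metric}

Fix $d\ge2$ and $\xi>0$. Let $W$ be a white noise on $\R^d\times(0,\infty)$, and let $\mathfrak K$ be the indicator of the unit ball, normalized in $L^2$. For $n\ge0$, put
\[
h_n(x)=\int_{\R^d}\int_{2^{-n}}^1\mathfrak K\Big(\frac{y-x}t\Big)t^{-\frac{d+1}2}\,W(dy,dt),\qquad
D_n(x,y)=\inf_{P:x\to y}\int_Pe^{\xi h_n}\,ds .
\]
The functions $h_n$ converge to a random distribution $h$, which agrees with the whole-space log-correlated Gaussian field up to a continuous function \cite[Lemma 4.2]{thick}. The exponential metric of $h$ should be the limit of $D_n$ after normalization.

Two exponents describe the size of $D_n$. The point-to-point exponent $Q$ and the set-to-set exponent $\wt Q$ are defined by
\begin{equation}\label{eq:exponents}
\operatorname{Med}D_n(x,y)=2^{-(1-\xi Q)n+o(n)},\qquad \operatorname{Med}D_n(K_1,K_2)=2^{-(1-\xi\wt Q)n+o(n)},
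\end{equation}
where $x\neq y$, and $K_1,K_2$ are disjoint compact sets with non-empty interiors.

In the plane, $Q=\wt Q>0$ for all $\xi$ \cite{DGtight,DGS}. The limit is the Liouville quantum gravity metric, constructed for a different mollification in \cite{DDDF,GM} when $Q>2$ and in \cite{DGtight,DGunique} in general. For $d\ge3$, Ding, Gwynne and Zhuang \cite{DGZ} proved that $Q$ exists and that the metrics are tight when $Q>\sqrt{2d}$. Contreras Hip and Zhuang studied the resulting subsequential limits \cite{CZweak} and gave bounds on the set-to-set exponent \cite{CZbounds}.

A phase with no planar counterpart was discovered in \cite[Theorem 1.7]{thick}: for large $d$ and $\xi$, the exponent $\wt Q$ is negative if it exists. Since $Q\ge0$, sets are then exponentially closer to each other than typical points are. The authors call this phase \emph{super-supercritical} and ask whether it carries a metric \cite[Problem 5.7]{thick}. In \cite[Remark 1.8]{thick} they conjecture that a limit, if there is one, has three properties: set-to-set distances are positive and finite; all non-singular points have negative thickness; and some pairs of non-singular points are at infinite distance.

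\subsection{Main results}

Let $\mathfrak a_n$ be the median of $D_n(\partial B_1,\partial B_2)$. We use the topology on lower semicontinuous functions, as in \cite{DGtight}. In it, $f_n\to f$ means that $\liminf f_n(z_n)\ge f(z)$ whenever $z_n\to z$, and that every $z$ admits a sequence $z_n\to z$ with $f_n(z_n)\to f(z)$. Metrics may take the value $\infty$.

\begin{theorem}\label{thm:main}
For every $d\ge2$ and $\xi>0$, the metrics $\mathfrak a_n^{-1}D_n$ converge in probability to a lower semicontinuous metric $D$ on $\R^d$, which is almost surely determined by $h$. For disjoint closed balls $K_1,K_2$, we also have $\mathfrak a_n^{-1}D_n(K_1,K_2)\to D(K_1,K_2)$ in probability.
\end{theorem}

\begin{theorem}\label{thm:exponent}
For disjoint compact sets $K_1,K_2$ with non-empty interiors, the random variables $\log(D_n(K_1,K_2)/\mathfrak a_n)$ are tight. The exponent $\wt Q$ exists, and $Q=\max\{\wt Q,0\}$.
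\end{theorem}

A point $x$ is \emph{singular} if $D(x,y)=\infty$ for all $y\ne x$.

\begin{theorem}\label{thm:geometry}
Almost surely, the following hold.
\begin{enumerate}
\item $0<D(K_1,K_2)<\infty$ for all disjoint compact sets $K_1,K_2$ with non-empty interiors.
\item A point $x$ is singular if $\limsup_n h_n(x)/(n\log2)>\wt Q$, and non-singular if this upper limit is less than $\wt Q$.
\item Any two non-singular points are joined by a $D$-geodesic of finite length.
\end{enumerate}
\end{theorem}

Thus Problem 5.7 of \cite{thick} has a positive answer. The first two conjectured properties are true and the third is false. Together with \cite[Theorem 1.7]{thick}, Theorem~\ref{thm:exponent} also gives $Q=0$ for large $d$ and $\xi$, as was expected there. The proofs treat all phases at once, but they are designed for the case $\wt Q\le0$.

\subsection{Overview of the proof}

Earlier constructions join paths either by making them cross in the plane or by passing through typical points. Neither is possible when $\wt Q<0$. Our substitute is Theorem~\ref{thm:glue}, which states that
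\[
D_n(x,y)\le\Theta_n\,(U(x)+U(y))\qquad\text{for all }x,y\in B_1,
\]
where $\Theta_n$ has bounded moments and $U(x)$ is an explicit function of $h_0(x),\dots,h_n(x)$. The form of this inequality is borrowed from Haj\l asz \cite{Haj}. Every short path contains points where $U$ is small, so any two short paths can be joined cheaply.

We prove the inequality by induction on $n$ in Section~\ref{sec:glue}. A short path joins two prescribed balls of radius $2^{-J}$ with probability at least $2^{-CJ}$, and we must raise this probability to nearly one. We split the noise into three ranges of scales. The coarse range is moved by Gaussian isoperimetry. The middle range is chosen to have almost no influence. The fine range is resampled in a few places by Talagrand's inequality, and the damage is repaired with the induction hypothesis. The repairs, and the connections at the two ends, cost only a small fraction of the inductive constant.

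Section~\ref{sec:limits} deduces tightness, and Section~\ref{sec:unique} shows that two subsequential limits agree. There we follow the strategy of Gwynne and Miller \cite{GM} and Ding and Gwynne \cite{DGunique}: take the optimal bi-Lipschitz constants between the two limits, and improve one of them by adding bump functions to the field. Our bump functions are of a different kind. They cancel a long range of scales near the geodesic, so that both metrics homogenize there and have a deterministic ratio.

The percolation and superadditivity arguments of Section~\ref{sec:prelim} are adapted from \cite{DDDF,DGtight,DGZ}, and the use of independent annuli from \cite{GMlocal}.

\subsection{Basic notations}

We write $B_r(x)$ for an open Euclidean ball, $B_r=B_r(0)$, and $B_r(A)$ for the $r$-neighborhood of $A$. Let $\Z_j=d^{-1}2^{-j}\Z^d$, and let $[x]_j$ be a point of $\Z_j$ nearest to $x$. We call $j$ the \emph{depth} and $n$ the \emph{level}, and set
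\[
\A_j(x)=\{y:3\le2^j|y-x|\le100\}.
\]
Paths are rectifiable. The \emph{length} of $P$ is $\len_n(P)=\int_Pe^{\xi h_n}ds$, and its \emph{length measure} $\mu_P(A)$ is the length of the part of $P$ in $A$. We write $|\mu|$ for total mass, and $D_n(x,y;V)$ for the distance using paths in $V$.

Constants $c,C$ never depend on $n$. The symbol $\BB$ denotes an arbitrary fixed ball, and only the constants in probability bounds may depend on it. A family of random variables is \emph{tame} if each moment is bounded uniformly over the family. Sums and products of tame families are tame. If $Y_i(z)$ is tame, then a union bound shows that, for each $\gamma>0$,
\begin{equation}\label{eq:closure}
\sup_{i\ge j}2^{-\gamma(i-j)}\max\{Y_i(z):z\in\Z_i\cap B_{C2^{-j}}(x)\}\quad\text{is tame.}
\end{equation}

The field $h_{j,n}=h_n-h_j$ is independent of $h_j$, and $h_{j,n}(2^{-j}\cdot)$ has the law of $h_{n-j}$. Its restriction to $A$ depends only on the noise at points $(y,t)$ with \emph{center} $y\in B_{2^{-j}}(A)$. We have $\operatorname{Var}h_j(x)=j\log2$ and $\E(h_j(x)-h_j(y))^2\le C2^j|x-y|$. By the Dudley and Borell--TIS inequalities,
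\begin{equation}\label{eq:sup}
\PP\big[\sup\nolimits_{\BB}|h_j|\ge Cj+t\big]\le Ce^{-t^2/(Cj)},
\end{equation}
and the rescaled H\"older seminorms
\[
H_j(z)=\sup_{x,y\in B_{200\cdot2^{-j}}(z)}\frac{|h_j(x)-h_j(y)|}{(2^j|x-y|)^{1/3}}
\]
have uniformly Gaussian tails.

\section{Preliminary estimates}\label{sec:prelim}

In this section we prove the estimates that do not require joining two paths.

\subsection{Lower bounds}

Let $L_n=D_n(\partial B_1,\partial B_2)$ and $a_n=\inf\{a:\PP[L_n\le a]\ge p_0\}$, where $p_0>0$ is a small constant fixed in the next proof. We normalize by $a_n$ until Section~\ref{subsec:final}.

\begin{lemma}\label{lem:lower}
(i) $\PP[D_n(\partial B_\rho,\partial B_{2\rho})<c\rho a_n]\le Ce^{-c\rho}$ for $\rho\ge1$. (ii) $c\le a_{n+1}/a_n\le C$. (iii) The family $a_n/L_n$ is tame.
\end{lemma}

\begin{proof}
Call $z\in\Z_0$ open if $D_n(\partial B_1(z),\partial B_2(z))<a_n$. These events have probability at most $p_0$ and a finite range of dependence. Take $p_0$ small. By a Peierls argument, off an event of probability $Ce^{-c\rho}$, every self-avoiding $*$-connected chain of at least $\rho$ sites that starts in $B_{2\rho}$ has at least half of its sites closed. A path from $\partial B_\rho$ to $\partial B_{2\rho}$ crosses the annuli around the sites of such a chain, and these annuli have bounded overlap. This proves (i). By scaling,
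\begin{equation}\label{eq:peierls}
\PP\big[L_{m+k}<c\,a_m\exp(\xi\inf\nolimits_{B_2}h_k)\big]\le Ce^{-c2^k}.
\end{equation}

Fix $k$ and $c'$ such that $\PP[L_{m+k}<c'a_m]\le p_0/4$ for all $m$. Given $h_n$, the expected value of $\len_{n+k+1}(P)$ is a constant times $\len_n(P)$. Markov's inequality therefore gives $\PP[L_{n+k+1}\le Ca_n]\ge p_0/2$. Taking $m=n+1$ yields $a_{n+1}\le Ca_n$. Since also $a_{n+k}\ge c'a_n$, we obtain (ii).

For (iii), let $k=\lfloor\eta\log t\rfloor$ with $\eta$ small. Use \eqref{eq:peierls} with $m=n-k$ if $k<n$, and use $L_n\ge\exp(\xi\inf_{B_2}h_n)$ otherwise. By (ii) and \eqref{eq:sup}, $\PP[L_n<a_n/t]\le C_\eta t^{-c/\eta}$.
\end{proof}

\subsection{Regular sets}

Fix $\beta\in(0,1)$, and put $\eps=\min\{\beta,1-\beta\}/100$ and $\KK=10^4$. At level $n$, define
\[
w_i(x)=2^{-i}a_{n-i}e^{\xi h_i(x)},\qquad U_j(x)=\max_{j\le i\le n}2^{\beta(i-j)}w_i(x).
\]
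The weight $w_i(x)$ is the natural size of the distance across $B_{2^{-i}}(x)$. Note that $U_0\ge w_0=a_n$, and that $U_i\le2^{-\beta(i-j)}U_j$ for $i\ge j$.

\begin{definition}\label{def:regular}
A set $\Omega$ is \emph{$(j,M)$-regular} if the following hold for all $i\in[j,n]$ and $x,y\in\Omega$, with $M_i=M2^{\eps(i-j)}$.
\begin{enumerate}[(R1)]
\item $w_i(x)\le M_iw_i(y)$ if $|x-y|\le\KK2^{-i}$.
\item Every path from $x$ to $\partial B_{2^{-i}/\KK}(x)$ has length at least $w_i(x)/M_i$.
\item Some $x'\in B_{2^{-i}/\KK}(x)$ satisfies $U_i(x')\le M_iw_i(x)$. We call $x'$ a \emph{low point} near $x$ at depth $i$.
\end{enumerate}
\end{definition}

The next observation finds points with small $U_j$ on a given path. Let $\nu$ be a finite measure, $z\in\R^d$, and $I\subset(0,\infty)$ an interval. Apply the weak type maximal inequality to the image of $\nu$ under $|\cdot-z|$. This gives $\rho\in I$ such that
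\begin{equation}\label{eq:sphere}
\nu(\overline B_t(x))\le Ct|\nu|/|I|\qquad\text{for all }x\in\partial B_\rho(z),\ t>0 .
\end{equation}
We call this sphere \emph{$\nu$-cheap}. Suppose that a point $x$ of the sphere satisfies (R2) and lies on a path $P$ that leaves $\overline B_{2^{-j}/\KK}(x)$, with $\mu_P\le\nu$ on that ball. Then
\begin{equation}\label{eq:cheap}
w_i(x)\le CM2^{-(1-\eps)(i-j)}\,\frac{2^{-j}}{|I|}\,|\nu|\quad(i\ge j),\qquad\text{so}\qquad U_j(x)\le CM\frac{2^{-j}}{|I|}|\nu| .
\end{equation}
In particular, a path of diameter at least $2^{-j}/100$ in a $(j,M)$-regular set has a point with $U_j\le CM\len_n(P)$. We call it a \emph{cheap point} of the path.

\begin{lemma}\label{lem:regular}
For $\Omega\subset B_{C2^{-j}}(z)$, the least $M\ge1$ for which $\Omega$ is $(j,M)$-regular is tame. Consequently, for all $\gamma,q>0$, the ball $\BB$ is $(j,2^{\gamma j})$-regular with probability at least $1-C_{\gamma,q}2^{-qj}$.
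\end{lemma}

\begin{proof}
By \eqref{eq:closure} it suffices to treat $i=j$. Property (R1) follows from the bound on $H_j$. For (R2), apply Lemma~\ref{lem:lower}(iii) to annuli at depth $j+C$. If $j+C>n$, bound the field below along the path instead.

For (R3), we may scale to $j=0$ and consider one ball of radius $1/(2\KK)$. Let $k=\lfloor\eta\log t\rfloor$, and let $\Xi=\max_{i\le k\wedge n}\sup e^{\xi h_i}$, with the supremum over this ball. If $k\ge n$, then $U_0\le C^k\Xi a_n$ throughout the ball. Otherwise, the ball contains $c2^{dk}$ independent annuli at depth $k$. Off an event of probability $\exp(-c2^{dk})$, one of them has a crossing of $h_{k,n}$-length at most $2^{-k}a_{n-k}$. Off a further event of super-polynomially small probability, (R2) holds at all depths from $k$ on with $M=2^k$. The cheap point of the crossing then satisfies $U_0\le C^k\Xi a_n$. By \eqref{eq:sup}, $\PP[C^k\Xi>t]\le Ct^{-c/\eta}$, and $\eta$ is arbitrary.
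\end{proof}

To \emph{cut a path at depth $k$} is to mark its starting point $x_0$ and its successive exit points $x_{i+1}\in\partial B_{2^{-k}}(x_i)$, for $i<N$. Let $P^k$ be the polygon through these points. In a $(k,M)$-regular region, (R1) and (R2) give
\begin{equation}\label{eq:cut}
M^{-1}a_{n-k}\len_k(P^k)\le\sum_{i<N}w_k(x_i)\le M\min\{\len_n(P),\,a_{n-k}\len_k(P)\}.
\end{equation}

\begin{lemma}\label{lem:exponent}
We have $a_n\ge2^{-o(k)}a_ka_{n-k}$ uniformly in $n\ge k$, and $\lambda=\lim n^{-1}\log_2a_n$ exists.
\end{lemma}

\begin{proof}
Apply \eqref{eq:cut} to a shortest crossing of $B_2\setminus B_1$, and bound $\len_k(P^k)$ below by (R2) at level $k$. For each $\gamma>0$, this gives $L_n\ge2^{-\gamma k}a_ka_{n-k}$ with probability tending to $1$ as $k\to\infty$. The first claim follows. Iterating it with $k$ fixed gives $\liminf n^{-1}\log_2a_n\ge k^{-1}\log_2a_k-o_k(1)$.
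\end{proof}

We set $\wt Q=(1+\lambda)/\xi$.

\subsection{Independence across annuli}

\begin{lemma}\label{lem:annuli}
For each $\eta>0$ there is $q$ with the following property. Let $Y_j(z)\ge0$, $z\in\Z_j$, be determined by the noise with centers in $\{1\le2^j|y-z|\le200\}$, and suppose that $\E e^{qY_j(z)}\le2$. Then, with probability at least $1-C2^{-k}$,
\[
\sum_{j=1}^iY_j([x]_j)\le\eta i\qquad\text{for all }x\in\BB\text{ and }i\ge k .
\]
The same conclusion holds for $Y_j=(H_j-\tau)_+$ if $\tau$ is large enough.
\end{lemma}

\begin{proof}
There are at most $C_\BB C^i$ sequences $([x]_j)_{j\le i}$. Along each of them, the variables whose depths are congruent modulo $9$ are independent. H\"older's inequality gives $\E\exp(\frac q9\sum_{j\le i}Y_j)\le2^i$, and a union bound proves the first claim.

For the second, $H_j([x]_j)\le\sum_{l\le j}2^{-(j-l)/3}V_l$, where $V_l$ is the corresponding seminorm of $h_{l-1,l}$ on $B_{400\cdot2^{-l}}([x]_l)$. The $V_l$ are independent and have Gaussian tails. By convexity, $\sum_{j\le i}(H_j-\tau)_+\le C\sum_{l\le i}(V_l-\tau/C)_+$, so the same union bound applies.
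\end{proof}

Let $X_j(x)=H_j([x]_j)+\log M$, where $M\ge1$ is least such that $\A_j(x)$ is $(j,M)$-regular. Then $X_j(x)\le CH_j([x]_j)+\log M^\circ$, where $M^\circ$ is the regularity constant of a slightly larger annulus around $[x]_j$ for the field $h_{j,n}$. The variable $M^\circ$ is tame, and it is local in the sense of Lemma~\ref{lem:annuli}. Hence for each $\eta$ there is $t$ such that, with probability at least $1-C2^{-k}$,
\begin{equation}\label{eq:LD}
\sum_{j=1}^i(X_j(x)-t)_+\le\eta i\qquad\text{for all }x\in\BB\text{ and }k\le i\le n .
\end{equation}
In particular, $X_j(x)\le t+1$ for all but $\eta i$ depths $j\le i$.

\section{The gluing estimate}\label{sec:glue}

In this section we prove the following theorem. Define
\[
\Theta_n=\sup_{x,y\in B_1}\frac{D_n(x,y;B_{50})}{U_0(x)+U_0(y)} .
\]

\begin{theorem}\label{thm:glue}
For each $\beta\in(0,1)$, the family $(\Theta_n)$ is tame. Moreover, $a_n=2^{\lambda k+o(k)}a_{n-k}$ uniformly in $n\ge k$.
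\end{theorem}

Put $p_1=4d/\beta$. Let $R_n\ge1$ be least such that $\PP[\Theta_n>R_nt]\le t^{-p_1}$ for all $t\ge1$. It is finite, as one sees by using straight segments. When working at level $n$, we write $R=\max_{m<n}R_m$. No constant below depends on $R$.

\subsection{Improving the tail}

\begin{lemma}\label{lem:tail}
The family $\Theta_m/R$, indexed by $m\le n$ and $n\ge1$, is tame. In particular, $R_n\le CR$.
\end{lemma}

\begin{proof}
Suppose that $\PP[\Theta_m>Rt]\le Ct^{-p}$ for all $m<n$, as is true for $p=p_1$. We prove this bound for all $m\le n$ with $p+c$ in place of $p$, where $c$ is independent of $p$. The lemma then follows by iteration. The argument is the same for each $m$, so we take $m=n$.

Let $t$ be large and $k=\lfloor(c_0/p)\log_2t\rfloor$. If $c_0$ is small, \eqref{eq:sup} shows that $2^{2k}\sup_{B_{60}}w_{k\wedge n}\le t^{1/8}a_n$ off an event of probability $Ct^{-2p}$, and that $2^{k\wedge n}\le t^{1/8}$. If $k\ge n$, straight segments give $\Theta_n\le t$. So assume that $k<n$. We may also assume that $B_{60}$ is $(k,2^{\eps k})$-regular.

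For $z\in\Z_k\cap B_3$, let $\Theta^\circ(z)$ be the copy of $\Theta_{n-k}$ defined by $h_{k,n}$ around $z$. These variables are independent at distance greater than $102\cdot2^{-k}$. Off an event of probability
\[
C2^{dk}(t2^{\beta k/2})^{-p}+C2^{2dk}t^{-3p/2}\le Ct^{-p-c},
\]
all of them are at most $Rt2^{\beta k/2}$, and the set $\mathcal Z$ where they exceed $Rt^{3/4}$ has diameter at most $102\cdot2^{-k}$.

Since $d\ge2$, we can join $x,y\in B_1$ by a curve of bounded Euclidean length that avoids $B_{2^{1-k}}(\mathcal Z)$, except within $1000\cdot2^{-k}$ of $x$ and $y$. Place $C2^k$ low points of depth $k$ along it, and join consecutive points using the variables $\Theta^\circ$. Boundedly many steps are near $x$. Each of them costs at most
\[
CRt2^{\beta k/2+3\eps k}U_k(x)\le CRt2^{-\beta k/4}U_0(x),
\]
and similarly near $y$. The other steps cost at most $CRt^{7/8}a_n$ in total. Hence $\Theta_n\le Rt$.
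\end{proof}

From now on we add the following property to Definition~\ref{def:regular}.
\begin{enumerate}
\item[(R4)] If $x$ and $y$ are joined by a curve in $\Omega$ of Euclidean length at most $\KK2^{-i}$, then they are joined, within distance $2^{-i}/\KK$ of that curve, by a path of length at most $RM_i(U_i(x)+U_i(y))$.
\end{enumerate}
Lemma~\ref{lem:regular} and \eqref{eq:LD} remain valid. Indeed, place boundedly many low points of depth $i+C$ along the curve and apply Lemma~\ref{lem:tail}. If $i+C>n$, use the curve itself.

Suppose that a path $P$ from $x$ to $y$ lies well inside a $(k,M)$-regular region. Cutting it at depth $k$ and using (R3), (R4) and \eqref{eq:cut}, we obtain
\begin{equation}\label{eq:refine}
D_n(x,y;B_{3\cdot2^{-k}}(P))\le CRM^4\big(U_k(x)+U_k(y)+a_{n-k}\len_k(P)\big).
\end{equation}

\subsection{The contraction}

\begin{proposition}\label{prop:key}
Let $\eps_0>0$. For every sufficiently large $J$ there is $C_J$ such that, if $n\ge C_J$ and
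\begin{equation}\label{eq:hyp}
a_n\le2^{(\lambda+\eps)J}a_{n-J},
\end{equation}
then $\PP[\Theta_n>C_J+R/2]\le\eps_0$.
\end{proposition}

\begin{proof}
Let $p=2^{-3dJ}$. Fix $u,v\in\Z_J\cap B_4$ with $1\le|u-v|\le5$. Let $F$ be the event that there are \emph{no} points $x\in B_{60\cdot2^{-J}}(u)$ and $y\in B_{60\cdot2^{-J}}(v)$ with
\begin{equation}\label{eq:goal}
U_J(x)\le2^{12\eps J}w_J(u),\quad U_J(y)\le2^{12\eps J}w_J(v),\quad D_n(x,y;B_{50})\le(C_J'+R/10)a_n .
\end{equation}
We will show that $\PP[F]\le2p$ for a suitable $C'_J$.

This suffices. With probability tending to $1$ as $J\to\infty$, the event $F$ occurs for no pair $(u,v)$, the ball $B_{50}$ is $(J,2^{\eps J})$-regular, and some $x^*\in B_{1/2}(3e_1)$ has $U_0(x^*)\le2^{\eps J}a_n$. For $x\in B_1$, use \eqref{eq:goal} with $u=[x]_J$ and $v=[x^*]_J$, and attach $x$ and $x^*$ by (R4) at depth $J$. Since $U_J\le2^{-\beta J}U_0$, this gives
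\[
D_n(x,x^*;B_{50})\le(C_J'+R/10)a_n+CR2^{(16\eps-\beta)J}U_0(x).
\]
The proposition follows.

\medskip\noindent\textbf{Step 1: a short path with probability at least $p$.}
Let $E$ be the event that some path $P\subset B_{48}$ of length at most $2^Ja_n$ has subpaths $P_u\subset B_{50\cdot2^{-J}}(u)$ and $P_v\subset B_{50\cdot2^{-J}}(v)$, of diameter at least $2^{-J}/10$, with
\[
\len_n(P_u)\le2^{6\eps J}w_J(u),\qquad\len_n(P_v)\le2^{6\eps J}w_J(v).
\]
We claim that $\PP[E]\ge p$.

Work first at level $n-3$, where \eqref{eq:hyp} holds up to a constant. With probability at least $p_0$, the annulus $B_2\setminus B_1$ has a crossing of length at most $a_{n-3}$. Take subpaths crossing $B_{1.2}\setminus B_1$ and $B_2\setminus B_{1.8}$, and cut each at depth $J$. By \eqref{eq:cut}, (R2) at level $J$, and \eqref{eq:hyp}, each of them satisfies $\sum_iw_J(x_i)\ge2^{-4\eps J}a_{n-3}$ with high probability. So each has a piece of length at most $2^{4\eps J}w_J(x_i)$. By pigeonhole, there are deterministic $u',v'\in\Z_J$ with $1/2\le|u'-v'|\le4.1$ such that, with probability at least $c2^{-2dJ}$, these pieces start near $u'$ and $v'$ and have lengths at most $2^{5\eps J}w_J(u')$ and $2^{5\eps J}w_J(v')$.

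Apply a similarity taking $(u',v')$ to $(u,v)$. Its ratio $s$ lies in $[1/5,10]$, and the field becomes the integral over $t\in(s2^{3-n},s)$. The scales between $s$ and $1$ on $B_{48}$, and the scales between $s2^{-J}$ and $2^{-J}$ at $u$ and $v$, contribute a factor at most $2^{\eps J/4}$ off an event of probability $e^{-cJ^2}$. The missing scales $t\in(2^{-n},s2^{3-n})$ are independent of the rest and have bounded variance. By Markov's inequality, with conditional probability at least $1/2$ they increase the three lengths by at most a constant factor. The claim follows.

\medskip\noindent\textbf{Step 2: two nearby configurations.}
Suppose that $\PP[F]>2p$. Let $C_0$ be a large constant. For an integer $k_0\ge J$, put $A=\exp(C_0\sqrt{Jk_0})$. Then choose $\eta>0$ small in terms of $J$ and $A$, put $\gamma=\eta/10^4$, and choose $k=k(k_0)$ large in terms of all these parameters.

Let $\mathcal R$ be the event that $B_{50}$ is both $(J,2^{\eps J})$-regular and $(k,2^{\gamma k})$-regular, and that for each $x\in B_{50}$ the annulus $\A_j(x)$ is $(j,M)$-regular for all but $k/100$ depths $j\le k$. Here $M$ comes from \eqref{eq:LD} and does not depend on $J,k_0,\eta$. For large $J$ and $k$ we have $\PP[\mathcal R^c]\le p^3/300$.

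Let $\mathcal F_i=\sigma(h_1,\dots,h_i)$. Iterate the map $k_0\mapsto k(k_0)$ starting from $J$. Martingale increments are orthogonal, so among the first $10^5p^{-6}$ iterates there is a $k_0$ with
\begin{equation}\label{eq:mart}
\E\big|\PP[E\mid\mathcal F_k]-\PP[E\mid\mathcal F_{k_0}]\big|\le p^3/300 .
\end{equation}
Thus $k_0,k$ and $A$ are bounded in terms of $J$, and their choice does not involve $F$. We take $C_J'$ larger than every possible value of $2^{J+1}A$, and assume that $n>k$.

Write a configuration as $(\omega_1,\omega_2,\omega_3)$. Here $\omega_1=(h_1,\dots,h_{k_0})$, the middle part $\omega_2$ is the noise with $2^{-k}<t\le2^{-k_0}$, and $\omega_3$ is the noise with $t\le2^{-k}$. By \eqref{eq:mart} and Markov's inequality, the set
\[
G_E=\big\{\omega_1:\ \PP_{\omega_2}\big[\PP[E\cap\mathcal R\mid\omega_1,\omega_2]<p/4\big]<p/8\big\}
\]
has probability at least $p/4$. So does $G_F=\{\omega_1:\PP[F\cap\mathcal R\mid\omega_1]\ge p/2\}$.

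Borell's inequality \cite{Bor} states that enlarging a set of Gaussian measure $\Phi(a)$ by the Cameron--Martin ball of radius $t$ gives measure at least $\Phi(a+t)$, where $\Phi$ is the standard normal distribution function. Hence there are $\omega_1\in G_F$ and $\omega_1'\in G_E$ that differ by the shift $W\mapsto W+g$, where $g$ is supported on $\{t>2^{-k_0}\}$ and $\|g\|_2^2\le CJ$. Let $f_i$ be the resulting change in $h_i$. By Cauchy--Schwarz, $e^{\xi|f_i|}\le A$ for all $i$. By the definitions of $G_E$ and $G_F$, there is a single $\omega_2$ with
\[
\PP[E\cap\mathcal R\mid\omega_1',\omega_2]\ge p/4,\qquad\PP[F\cap\mathcal R\mid\omega_1,\omega_2]\ge p/4 .
\]

Split $\omega_3$ into independent \emph{blocks}, according to the cube $b$ of side $2^{-k}/d$ that contains the center. Talagrand's inequality \cite{Tal} states that, for any set $S$ in a product space, $\PP[S]\,\PP[d_T(\cdot,S)\ge t]\le e^{-t^2/4}$, where
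\[
d_T(x,S)=\sup_{\alpha\ge0,\ \|\alpha\|_2\le1}\ \inf_{y\in S}\sum_{b:x_b\ne y_b}\alpha_b .
\]
So there is $\omega'=(\omega_1',\omega_2,\omega_3')\in E\cap\mathcal R$ such that $\omega_3'$ is within $d_T$-distance $C\sqrt J$ of the corresponding section of $F\cap\mathcal R$. Quantities computed in $\omega'$ will carry a prime.

Let $P$ be the path given by $E$ in $\omega'$, and let $\mu$ be its length measure there. Call $z\in\R^d$ \emph{heavy} if $\mu(B_{2^{10-k}}(z))\ge2^{-\eta k/100}|\mu|$. Put $b^*=B_{10\cdot2^{-k}}(b)$. Let $\alpha_b=\mu(b^*)$ if $b^*$ contains a point that is not heavy, and $\alpha_b=0$ otherwise. Then $\|\alpha\|_2\le C2^{-\eta k/200}|\mu|$. We can therefore choose $\omega=(\omega_1,\omega_2,\omega_3)\in F\cap\mathcal R$ with
\begin{equation}\label{eq:broken}
\sum_{b\text{ broken}}\alpha_b\le C\sqrt J\,2^{-\eta k/200}|\mu|,
\end{equation}
where $b$ is \emph{broken} if $\omega_3$ and $\omega_3'$ differ in block $b$. We have $h_i'=h_i+f_i$ everywhere for $i\le k$. The same identity holds for all $i$ at distance more than $2^{-k}$ from the broken blocks.

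We now reach a contradiction by verifying \eqref{eq:goal} in $\omega$. For $x\in P$, let $\hat x$ be a low point of $\omega$ near $x$ at depth $k$.

\medskip\noindent\textbf{Step 3: enclosing the heavy points.}
Let $z$ be heavy. Call $j$ a \emph{record} if $2^{\eta j}\mu(B_{2^{-j}}(z))\ge2^{\eta l}\mu(B_{2^{-l}}(z))$ for all integers $l\le j$. The running maximum of this sequence is at most $|\mu|$ at depth $0$. It grows only at records, and by a factor at most $2^\eta$ each time. As $z$ is heavy, all but $k/100$ depths in $[1,k-10]$ are records. Choose a record $j\in[k/4,k/2]$ such that $\A_j(z)$ is $(j,M)$-regular in both configurations. With $r=2^{-j}$,
\begin{equation}\label{eq:record}
\mu(B_s(z))\le(2s/r)^\eta\mu(B_r(z))\qquad(s\ge r).
\end{equation}

Select disjoint balls among the $B_r(z)$, greedily by decreasing radius, so that their doubles cover all heavy points. At most $2^{\eta k/100}$ balls are selected. For a selected ball, let $\nu$ be the restriction of $\mu$ to $B_{100r}(z)\setminus B_r(z)$. By \eqref{eq:record}, $|\nu|\le C\eta\mu(B_r(z))$. Choose a $\nu$-cheap sphere around $z$ with radius in $[5r,6r]$, and let $\widehat B$ be the closed ball it bounds.

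The balls $\widehat B$ are pairwise disjoint or nested. To see this, suppose that a point $x\in\partial\widehat B$ lies in the ball $\widehat B_1$ of another selected ball $B_{r_1}(z_1)$ with $r_1\le r$. Then $B_{r_1}(z_1)\subset B_{7r_1}(x)$, and $\mu=\nu$ on $B_{r_1}(z_1)$. By \eqref{eq:sphere}, and by \eqref{eq:record} for $z_1$,
\[
\mu(B_{r_1}(z_1))\le C\eta\frac{r_1}r\mu(B_r(z))\le C\eta\frac{r_1}r\Big(\frac{26r}{r_1}\Big)^\eta\mu(B_{r_1}(z_1)).
\]
This is impossible for small $\eta$. We keep only the maximal balls $\widehat B$.

Let $x\in P\cap\partial\widehat B$. For $j\le i\le k$, (R1) in $\omega$ and \eqref{eq:cheap} in $\omega'$ give
\[
w_i(\hat x)\le CAM^22^{-(1-2\eps)(i-j)}|\nu| .
\]
Also $U_k(\hat x)\le2^{\gamma k}w_k(x)$, and $k-j\ge k/2$. Hence $U_j(\hat x)\le CAM^2|\nu|$. By (R4) in $\omega$, any two such points $\hat x,\hat y$ are joined at cost $CRAM^3|\nu|$. Doing this once for every ball costs at most
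\begin{equation}\label{eq:bridges}
CRAM^3\eta|\mu| .
\end{equation}

\medskip\noindent\textbf{Step 4: the two ends.}
Let $\mathsf e(dy)=(\int g(y,t)^2dt)\,dy$. Choose $x_u\in P_u$ on a sphere that is cheap for the sum of $\mu$, $\mu_{P_u}$ and $\mathsf e$, each normalized to have mass one, using an interval of length $c2^{-J}$. Then $\mu(B_s(x_u))\le C2^Js|\mu|$ for all $s$. Each $\widehat B$ has radius at most $6\cdot2^{-k/4}$ and mass at least $2^{-\eta k/100}|\mu|$, so none of them contains $x_u$.

Similarly, $\mathsf e(B_{2^{-l}}(x_u))\le C2^{J-l}J$. Applying Cauchy--Schwarz to each scale gives
\[
|f_i(x_u)-f_J(x_u)|\le C\sum_{l\ge J}(2^{J-l}J)^{1/2}\le C\sqrt J\qquad(i\ge J).
\]
By \eqref{eq:cheap} and (R1) in $\omega'$, we have $w_i'(x_u)\le C2^{8\eps J}2^{-(1-\eps)(i-J)}w_J'(x_u)$. For $J\le i\le k$, the same bound holds without primes, up to the factor $e^{C\sqrt J}$. In particular, the large factor $A$ does not appear. Passing from $x_u$ to $\hat x_u$ as in Step 3, we obtain $U_J(\hat x_u)\le2^{12\eps J}w_J(u)$. Choose $x_v$ in the same way.

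\medskip\noindent\textbf{Step 5: repairing the path.}
Follow $P$ from $x_u$ to $x_v$. On meeting a ball $\widehat B$, jump to the last visit to that ball. This leaves at most $1+2^{\eta k/100}$ arcs of $P$, and they contain no heavy points.

Cut each arc at depth $k$. Let $\ell_i$ be the $\omega'$-length of its $i$th complete piece, and $p_i$ a cheap point of that piece in $\omega'$. Call the piece \emph{intact} if no broken block is within $2^{-k}$ of it. Put $q_i=p_i$ if the piece is intact, and $q_i=\hat p_i$ otherwise. In both cases $U_k(q_i)\le CA2^{2\gamma k}\ell_i$.

If pieces $i$ and $i+1$ are both intact, go from $q_i$ to $q_{i+1}$ along $P$. These steps cost at most $2A|\mu|$ in total. Otherwise use (R4), at cost $CRA2^{3\gamma k}(\ell_i+\ell_{i+1})$. In that case both pieces are counted in $\alpha_b$ for some broken $b$. By \eqref{eq:broken}, these steps cost at most $CRA\sqrt J\,2^{3\gamma k-\eta k/200}|\mu|$ in total.

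Finally, each endpoint $x$ of an arc has $\mu(B_{10\cdot2^{-k}}(x))\le C2^{-k/2}|\mu|$ by \eqref{eq:sphere}. So (R4) attaches $\hat x$ to the nearest $q_i$ at cost $CRA2^{3\gamma k-k/2}|\mu|$. If the arc has no complete piece, we join its two ends directly at the same cost.

Adding these costs to \eqref{eq:bridges}, we get
\[
D_n(\hat x_u,\hat x_v;B_{50})\le\big(2A+CRAM^3\eta+R\,o_k(1)\big)2^Ja_n\le(C'_J+R/10)a_n,
\]
by the choice of $\eta$ and then of $k$. Together with Step 4, this shows that $\omega\notin F$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:glue}}

By Lemma~\ref{lem:tail}, there is $t_0$ such that $\PP[\Theta_n>Rt]\le t^{-p_1}$ for $t\ge t_0$. Put $\eps_0=t_0^{-p_1}$. Then $\PP[\Theta_n>R]\le\eps_0$ implies $R_n\le R$. So Proposition~\ref{prop:key} shows that, for large $n$ satisfying \eqref{eq:hyp},
\begin{equation}\label{eq:noincrease}
R_n\le\max\{R,\ CC_J\}.
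\end{equation}

We first show that $R_n=2^{o(n)}$. The numbers $\Delta_n=\log_2(a_n/a_{n-J})-\lambda J$ have Ces\`aro mean zero. By Lemma~\ref{lem:exponent}, they are at least $-\gamma_JJ$, where $\gamma_J\to0$. Hence \eqref{eq:hyp} fails on a set of upper density at most $\gamma_J/\eps$. On that set we still have $R_n\le CR$. Therefore $\limsup n^{-1}\log R_n\le C\gamma_J$ for all large $J$, which proves the claim for every $\beta$.

Now suppose that \eqref{eq:hyp} fails. Apply (R4) at level $J$ with exponent $\beta/2$, where we now know that the constant is $2^{o(J)}$. With high probability, any $x,y\in B_1$ are joined in $B_2$ by a path $P$ with
\[
\len_J(P)\le2^{o(J)}\max_{i\le J}2^{\beta i/2-i}a_{J-i}\big(e^{\xi h_i(x)}+e^{\xi h_i(y)}\big).
\]
By \eqref{eq:refine}, with probability tending to $1$ as $J\to\infty$,
\[
\Theta_n\le R\,2^{o(J)}\Big(2^{-\beta J}+\max_{i\le J}2^{-\beta i/2}\,\frac{a_{J-i}a_{n-J}}{a_{n-i}}\Big).
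\]
The fraction is at most $2^{o(J)}$ by Lemma~\ref{lem:exponent}. It is also at most $C^i2^{-\eps J+o(J)}$, because \eqref{eq:hyp} fails. Using the first bound for $i\ge cJ$ and the second for $i<cJ$, we get $\Theta_n\le2^{-c'J}R$. So for one large $J$, \eqref{eq:noincrease} holds for all large $n$. Hence $\sup_nR_n<\infty$, and Lemma~\ref{lem:tail} shows that $(\Theta_n)$ is tame.

Lastly, (R3) and (R4) at level $k$ give a path from $B_{1/2}$ to the complement of $B_3$ with $\len_k(P)/a_k$ tame. Apply \eqref{eq:refine} to it, with its endpoints moved to nearby low points of depth $k$. This gives $a_n\le2^{o(k)}a_ka_{n-k}$, and Lemma~\ref{lem:exponent} gives the reverse bound. \qed

\section{Subsequential limits}\label{sec:limits}

In this section we prove tightness and two estimates needed for uniqueness. We absorb the constant $R$ into $M$, and divide all lengths and weights by $a_n$. Thus $\dd_n=D_n/a_n$ and $w_i=\mathfrak c_{n,i}e^{\xi h_i}$, where $\mathfrak c_{n,i}=2^{-i}a_{n-i}/a_n$. By Theorem~\ref{thm:glue},
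\begin{equation}\label{eq:scaling}
\mathfrak c_{n,i}/\mathfrak c_{n,j}=2^{-\xi\wt Q(i-j)+o(i-j)}\qquad\text{uniformly in }j\le i\le n .
\end{equation}
Unless stated otherwise, $\beta=1/2$. Geodesics of $\dd_n$ exist. By Lemma~\ref{lem:lower}(i), those of bounded length that start in a bounded set stay in a large ball with high probability, uniformly in $n$.

\subsection{Tightness}

Let $\mathcal K$ be the set of disjoint pairs $(K_1,K_2)$ in which $K_1$ is a closed ball, and $K_2$ is a closed ball or the complement of an open ball. We parametrize $\mathcal K$ by centers and positive radii.

\begin{lemma}\label{lem:reconnect}
For $n\ge k$, the following holds with probability at least $1-C2^{-k}$. Let $x\in\BB$, and let $P_1,P_2$ be paths from $\overline B_{2^{-k}}(x)$ to $\partial B_{5\cdot2^{-k/2}}(x)$ of total length $T$. Then they are joined, outside $\overline B_{2^{-k}}(x)$, by a path of length at most $CT/k$. The same bound holds for the distance from $P_1$ to any set $K$ that meets $\overline B_{2^{-k}}(x)$ and is a ball of radius at least $2^{-k/4}$ or the complement of a ball.
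\end{lemma}

\begin{proof}
By \eqref{eq:LD}, at least $k/4$ depths $j\in[k/2,k]$ have $X_j(x)\le C$. The shells $\{4\le2^j|y-x|\le5\}$ are disjoint, so one of them carries length at most $4T/k$. Apply (R4) to cheap points of its two crossings. For the last claim, replace the second cheap point by a low point in $K\cap\A_j(x)$.
\end{proof}

On the event of the lemma, an arbitrary change of the field in $B_{2^{-k}}(x)$ changes $\dd_n(K_1,K_2)$ by a factor at most $1+C/k$, provided that $K_1\cup K_2$ avoids $B_{5\cdot2^{-k/2}}(x)$. Indeed, we can reconnect a geodesic of either field around this ball.

\begin{proposition}\label{prop:tight}
The functions $\log\dd_n$ on $\mathcal K$ are tight in the local uniform topology. For a subsequential limit $\dd$, put $D(x,x)=0$ and
\[
D(x,y)=\lim_{s\downarrow0}\dd(\overline B_s(x),\overline B_s(y))\qquad(x\ne y).
\]
Almost surely $D$ is a lower semicontinuous metric, and $\dd(K_1,K_2)=D(K_1,K_2)$ on $\mathcal K$. Convergence of $\dd_n$ to $\dd$ on $\mathcal K$ implies convergence to $D$ as lower semicontinuous functions.
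\end{proposition}

\begin{proof}
For a fixed pair, (R2) bounds $\dd_n(K_1,K_2)$ below, and (R3) and (R4) bound it above. By the last claim of Lemma~\ref{lem:reconnect}, enlarging both sets by $2^{-k}$ changes the distance by a factor at most $1+C/k$. This gives equicontinuity, and hence tightness.

Convergence on $\mathcal K$ gives the lower bound in the definition of convergence of lower semicontinuous functions. A diagonal argument gives the recovery sequences. The identity $\dd(K_1,K_2)=D(K_1,K_2)$ follows from this and the continuity of $\dd$. Positivity of $D$ follows from positivity of $\dd$.

For the triangle inequality at a point $y$, take almost optimal paths from near $x$ to near $y$, and from near $y$ to near $z$. Join them by Lemma~\ref{lem:reconnect}. By Fatou's lemma, almost surely the event of that lemma holds for arbitrarily large $k$ along a further subsequence of levels. Now let $k\to\infty$.
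\end{proof}

\subsection{Bypassing a ball}

We add one more property to Definition~\ref{def:regular}.
\begin{enumerate}
\item[(R5)] Whenever $\A_i(z)\subset\Omega$, there is $q\in\A_i(z)$ with $U_i(q)\le M_iw_i(q)$ and the following property. Put $r=2^{-i}$. For every path $P$ in $\overline B_{10r}(z)\setminus B_{5r}(z)$ from the outer to the inner sphere, there is a path in $\A_i(z)\setminus B_{4r}(z)$ from the starting point of $P$ to $q$, of length at most $\len(P)+M_iw_i(q)$.
\end{enumerate}
Applying (R5) at both ends has two consequences.
\begin{itemize}
\item A geodesic with endpoints outside $B_{10r}(z)$ has length at most $2M_iw_i(q)$ between its first and last visits to $\overline B_{5r}(z)$.
\item Changing the field arbitrarily in $B_{4r}(z)$ changes distances between sets outside $B_{10r}(z)$ by at most $2M_iw_i(q)$.
\end{itemize}

\begin{lemma}\label{lem:bypass}
Lemma~\ref{lem:regular} remains true with (R5) included. It also remains true if regularity is required simultaneously for all fields $h_{j,n}+g$, where $g$ is any continuous function with oscillation at most a given constant, and the weights are computed with $h_{j,i}+g$.
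\end{lemma}

\begin{proof}
By \eqref{eq:closure} it suffices to treat one depth $i$. Suppose that (R1)--(R4) hold on $B_{100r}(z)$ with constant $M$. Let $q$ be a low point near $\partial B_{6r}(z)$. For $b\ge1$, let $S\ge1$ be least such that $w_{i'}\le S2^{b(i'-i)}w_i(q)$ on this ball for all $i'\ge i$. By \eqref{eq:sup}, any given moment of $S$ is bounded if $b$ is large. Adding $g$ changes $M$ and $S$ by bounded factors. So it suffices to prove (R5) with a constant $C_bM^{C_b}S$.

We use an iteration in the style of De Giorgi, in units where $Sw_i(q)=1$. Let $\rho_l=(7-2^{-l})r$. Let $\ell_l$ be the length of $P$ after it first reaches radius $\rho_l$, so that $\ell_l$ is increasing and bounded. Choose a sphere with radius in $[\rho_l,\rho_{l+1}]$ that is cheap for the part of $P$ of length $\ell_{l+1}$, and let $p$ be the first point of $P$ on it.

Take the geometric mean of \eqref{eq:cheap} and the bound defining $S$, with weights $1-\theta$ and $\theta=1/(10b)$. This gives $U_i(p)\le CM2^l\ell_{l+1}^{1-\theta}$. By (R4), we can join $p$ to $q$ at cost $M'2^l\ell_{l+1}^{1-\theta}+M'$, where $M'=CM^2$. Doing so saves the rest of $P$, which has length at least $\ell_l$.

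Put $N=(2^{1/\theta}M')^{1/\theta}$. We are done if $M'2^l\ell_{l+1}^{1-\theta}\le\ell_l+N$ for some $l$. If this fails for all $l$, induction gives $\ell_l+N\ge N2^{l/\theta}$, which contradicts boundedness.
\end{proof}

By Lemmas~\ref{lem:bypass} and~\ref{lem:annuli}, for each $\eta$ there is $M$ such that, with probability at least $1-C2^{-k}$, every $x\in\BB$ has $\A_j(x)$ regular in this stronger sense for all but $\eta k$ depths $j\le k$. The variables $X_j$ will still refer to (R1)--(R4) only.

\subsection{Homogenization at large scales}

\begin{lemma}\label{lem:homog}
There are a constant $C_1$ and numbers $\theta_n(N)\in[cN,CN]$ such that the following holds with probability tending to $1$ as $N\to\infty$, uniformly in $n$. Let $x,y\in B_{N\log^3N}$ satisfy $\big||x-y|-N\big|\le20$ and $U_0(x),U_0(y)\le N^{1/4}$, where $\beta=1/4$. Then
\[
\dd_n(x,y;B_{C_1N}(x))=(1+o(1))\theta_n(N).
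\]
\end{lemma}

\begin{proof}
Let $Z(x,y)=\dd_n(\overline B_5(x),\overline B_5(y))$, $Z=Z(0,Ne_1)$ and $\theta_n(N)=\E Z$. By (R3) and (R4), the distance between low points near $x$ and $x'$ is bounded by a sum of $C(1+|x-x'|)$ tame variables with a finite range of dependence. So $Z/N$ is tame. By Rosenthal's inequality, with high probability this distance is at most $C|x-x'|+N^{2/3}$ for all relevant $x,x'$ with $|x-x'|\le2N$. Lemma~\ref{lem:lower}(i) gives $\theta_n(N)\ge cN$, and confines the geodesics in question to $B_{C_1N}(x)$.

We bound the variance by the Efron--Stein inequality, as in first passage percolation \cite{Kes}. Let $P$ be a geodesic for $Z$. Resample the noise with centers in a cube $b$ of side $1/d$. This does not increase $Z$ unless $P$ comes near $b$. In that case, (R5) bounds the increase by a tame variable $T_b$. If $b$ is near an end of $P$, we reroute to the point $q$ of (R5), and go from there to the target ball using (R3) and (R4) for the resampled field. By (R2), we may also assume that $P$ has length at least $1/T_b$ near each such cube. The sum of the squared increases is therefore at most $CZ\max_bT_b^3$, where the maximum is over cubes near $P$. Since $\operatorname{diam}(P)/N$ is tame, we get $\operatorname{Var}Z\le CN^{1.1}$.

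By isotropy and Chebyshev's inequality, $Z(x',y')=(1+o(1))\theta_n(N)$ simultaneously for all pairs in a net of mesh $N/\log N$ with $|x'-y'|=N$. The net has polylogarithmically many elements. With high probability the whole region is $(0,N^{1/100})$-regular. Then (R4), (R5) and the first paragraph give $\dd_n(x,y)=Z(x',y')+o(N)$ for the nearest pair of the net.
\end{proof}

\section{Uniqueness of the limit}\label{sec:unique}

In this section we compare two levels $n,m\to\infty$ for the same noise. We pass to a subsequence along which $(\dd_n,\dd_m)$ converges in law to some $(\dd,\wt\dd)$, with associated metrics $D,\wt D$. Quantities at level $m$ carry a tilde. We may assume that $\kappa_i=\mathfrak c_{m,i}/\mathfrak c_{n,i}$ converges for each $i$. Let $c_*,C_*\in[0,\infty]$ be the best deterministic constants such that, almost surely,
\[
c_*\dd\le\wt\dd\le C_*\dd\qquad\text{on }\mathcal K .
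\]
Regularity, and the variables $X_j$, now refer to both levels and to both $\beta=1/2$ and $\beta=1/4$.

A point that is cheap at level $n$ need not be cheap at level $m$, so we move it slightly. Let $\pi x$ be a low point for level $m$ near $x$ at depth $n\wedge m$. Use $\beta=1/4$ for $\wt U$ and $\beta=1/2$ for $U$. In a $(j,M)$-regular region, (R1), (R3) and \eqref{eq:scaling} give
\begin{equation}\label{eq:pi}
\wt U_j(\pi x)\le CM^2\kappa_jU_j(x).
\end{equation}
Let $\widehat\dd_m(x,y)$ be the $\dd_m$-distance between the closed balls of radius $100\cdot2^{-n\wedge m}$ around $x$ and $y$.

\begin{lemma}\label{lem:concat}
Fix $N$ and $(K_1,K_2)\in\mathcal K$. Uniformly over $x_0,\dots,x_N\in\BB$ with $x_0\in K_1$ and $x_N\in K_2$,
\[
\dd_m(K_1,K_2)\le\sum_{i=1}^N\min\big\{\widehat\dd_m(x_{i-1},x_i),\ C_*\dd_n(x_{i-1},x_i)\big\}+o(1),
\]
where the error tends to $0$ in probability. If $C_*=\infty$, the second term in the minimum is omitted.
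\end{lemma}

\begin{proof}
Use a Skorokhod coupling, and pass to a subsequence along which the points converge. The lower limit of each minimum is at least the $\wt D$-distance between the limiting points. Now apply the triangle inequality for $\wt D$.
\end{proof}

\subsection{Bi-Lipschitz equivalence}

\begin{proposition}\label{prop:bilip}
We have $0<c_*\le C_*<\infty$.
\end{proposition}

\begin{proof}
Fix $(K_1,K_2)\in\mathcal K$ and a large $k$, and put $\delta=2^{-k/5}$. Let $\kappa(k)$ be a median of the numbers $\lim\kappa_j$ for $j\in[k/2,k]$. Let $P$ be a $\dd_n$-geodesic from $K_1$ to $K_2$, and let $x\in P\cap\BB$ be at distance at least $\delta$ from both sets. Write $X_i=X_i(x)$, and let $\ell_i$ be the length of $P$ between its first and last visits to $\overline B_{5\cdot2^{-i}}(x)$. By (R2), $w_i(x)\le e^{CX_i}\ell_i$.

We first use the hole-filling argument. The two parts of $P$ that account for $\ell_{i-1}-\ell_i$ contain cheap points in $\A_i(x)$. Joining these by (R4), and using that $P$ is a geodesic, gives
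\begin{equation}\label{eq:hole}
\ell_i\le Ce^{2X_i}(\ell_{i-1}-\ell_i).
\end{equation}

Call $j$ \emph{$(\eta,t)$-good} if $\sum_{l=j}^i(X_l-t)_+\le\eta(i-j+1)$ for all $i\in[j,n\wedge m]$. Apply \eqref{eq:LD} with $\eta/1000$ in place of $\eta$. An interval $[j,i]$ violating this condition, with $j\le k$, must have $i\le2k$. Covering the bad depths by disjoint violating intervals, we see that for a suitable $t$ all but $k/500$ depths in $[k/2,k]$ are $(\eta,t)$-good.

Use this first with $\eta=1/2$. By \eqref{eq:hole}, such a good depth $j$ satisfies $\ell_i\le C2^{-c(i-j)}\ell_j$ for all $i\ge j$. Then use it again with $\eta$ much smaller than this $c$. With high probability, every $x$ as above has a depth $j\in[k/2,k]$ that is good in both senses, satisfies $\kappa_j\le2\kappa(k)$, and satisfies (R5) with a bounded constant. The last condition gives $\ell_j\le Cw_j(x)$.

Choose level-$m$ low points near $\partial B_{7\cdot2^{-i}}(x)$ for $j\le i\le n\wedge m$, and join consecutive ones by (R4). By \eqref{eq:scaling}, the total $\dd_m$-cost is at most
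\[
\sum_{i\ge j}e^{C(X_i+X_{i+1})}\kappa_i\ell_i\le C\kappa_j\ell_j .
\]
Let $x'$ be the first point of $P$ after $x$ on a cheap sphere around $x$ with radius in $[4,4.9]\cdot2^{-j}$. Then $U_j(x')\le C\ell_j$, and (R2) gives $\dd_n(x,x')\ge cw_j(x)\ge c'\ell_j$. Attaching $\pi x'$ by \eqref{eq:pi} and (R4), we find
\[
\widehat\dd_m(x,x')\le C\kappa(k)\,\dd_n(x,x').
\]

Start at the last exit of $P$ from $B_\delta(K_1)$, and iterate $x\mapsto x'$ until the point lies in $B_\delta(K_2)$. For fixed $k$ the number of steps is tight, since each step has length at least $cw_j(x)$. By Lemma~\ref{lem:concat}, with probability tending to $1$ as $k\to\infty$,
\[
\wt\dd\big(\overline{B_\delta(K_1)},\overline{B_\delta(K_2)}\big)\le C\kappa(k)\,\dd(K_1,K_2).
\]
The constant $C$ does not depend on the pair. By symmetry, the same holds with $\dd,\wt\dd$ exchanged and $1/\kappa(k)$ in place of $\kappa(k)$. Both $\dd$ and $\wt\dd$ are positive, finite and continuous. So $\kappa(k)$ stays bounded away from $0$ and $\infty$, and the proposition follows.
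\end{proof}

\subsection{Equality of the optimal constants}

\begin{proposition}\label{prop:equal}
We have $c_*=C_*$.
\end{proposition}

\begin{proof}
Suppose not. Put $\kappa_*=\sqrt{c_*C_*}$, and fix $\gamma>0$ with $(1+\gamma)^{10}\kappa_*<C_*$.

\medskip\noindent\textbf{Step 1: good annuli.}
Fix $\tau$ from Lemma~\ref{lem:annuli} with $\eta=1/100$. For $z\in\Z_j$, use coordinates in which $z=0$ and $2^{-j}=1$. Let $G_j(z)$ be the event that $H_j(z)\le\tau+1$ and the following hold at both levels.
\begin{enumerate}[(G1)]
\item $\A_j(z)$ is $(j,M)$-regular for all fields $h_{j,n}+g$ in which $g$ has oscillation at most $10(\tau+1)$.
\item On $\A_j(z)$, we have $|h_{j,j+L}|\le H:=CL$, and the $1/3$-H\"older norm of $h_{j,j+L}$ is at most $M'$.
\item Put $N=2^L/L^2$. The rescaled field $h_{j+L,n}$ satisfies the conclusion of Lemma~\ref{lem:homog}, with relative error at most $\gamma/2$, for points $x$ in the shell $\{3.5\le|x|\le5\}$. This shell is $(j+L,N^{1/100})$-regular for all fields $h_{j+L,n}+g$ in which $g$ has oscillation at most $1$.
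\item $|W(g)|\le M''$ for all $g$ in a finite set $\mathcal G\subset L^2$, specified in Step 2.
\end{enumerate}
The constants are chosen in this order: $M$; the constants $s,\Lambda_0,\gamma'$ of Step 2; $L$; $M'$; $\mathcal G$; $M''$. Each of (G1)--(G4) is local in the sense of Lemma~\ref{lem:annuli}, and its probability can be made as close to $1$ as we like. So with probability at least $1-C2^{-k}$, for every $x\in\BB$, the event $G_j([x]_j)$ occurs for all but $k/10$ depths $j\le k$.

Let $\vartheta_i=\kappa_i\theta_{m-i}(N)/\theta_{n-i}(N)$, and pass to a subsequence along which every $\vartheta_i$ converges. Exchanging $n$ and $m$ inverts both $\vartheta_i$ and $\kappa_*$. We may therefore assume that, for infinitely many $k$, the set
\[
S_k=\{j\in[k/2,k]:\lim\vartheta_{j+L}\le\kappa_*\}
\]
has at least $k/4$ elements.

\medskip\noindent\textbf{Step 2: forcing the geodesic through a homogenized region.}
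Fix $(K_1,K_2)\in\mathcal K$ and $j\in S_k$, and suppose that $K_1\cup K_2$ avoids $B_{100}$ in the coordinates above. Let $G_j'(z)$ be the event that every $\dd_n$-geodesic from $K_1$ to $K_2$ has a subpath in $B_5$ whose endpoints $x,y$ satisfy
\begin{equation}\label{eq:deficit}
\widehat\dd_m(x,y)\le C_*\dd_n(x,y)-c_2w_j(z).
\end{equation}
We claim that there is $c_2>0$ with the following property, for large $n,m$. If $G_j(z)$ occurs and some geodesic $P$ meets $B_1$, then $W+g\in G_j'(z)$ for some $g\in\mathcal G$.

Measure lengths in units of $w_j(z)$. By (R5), $P$ has length at most $C$ in $B_5$. Choose a cheap sphere for this part of $P$, with radius $\rho\in[4.6,4.9]$. Let $p$ and $p'$ be the first and last points of $P$ on it. Then $U_j(p),U_j(p')\le C$, and (R2) gives $\dd_n(p,p')\ge c_1$. By (R4) at a larger depth, this forces $|p-p'|\ge c$.

Let $\Gamma$ be the curve that goes radially from $p$ to $\partial B_4$, along a shortest arc of $\partial B_4$, and radially out to $p'$. For small $s$, define
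\[
\varphi=\min\big\{1,\ (2-\operatorname{dist}(\cdot,\Gamma)/s)_+\big\}.
\]
Let $\chi$ be a $C/s$-Lipschitz cutoff with values in $[0,1]$, equal to $1$ on $\{3.5\le|x|\le\rho-s\}$ and to $0$ off $\{3.2\le|x|\le\rho\}$. Put
\[
f=\chi\cdot(H-h_{j,j+L})-(2H+\Lambda_0)\varphi .
\]
Then $f\ge0$ where $\varphi=0$, $f\le0$ outside $B_\rho$, and $f\le-\Lambda_0$ within distance $s$ of $\Gamma$.

By (G2), the possible functions $f$ form a relatively compact set in the uniform norm. A shift of $W$ supported on a thin range of small values of $t$ can add to the field a mollification of any given continuous function. Hence there is a finite set $\mathcal G$ of shifts, with centers in $\{3\le|y|\le5\}$, such that for each $f$ some $g\in\mathcal G$ adds a function $\hat f$, supported in $B_5$, with $f\le\hat f\le f+\gamma'$. We use rescaled copies of the same set at every depth. These shifts do not change $w_j(z)$.

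We now show that the new geodesics must follow $\Gamma$ somewhere. By (R1), (R3) and (R4), the points $p$ and $p'$ are joined within distance $s$ of $\Gamma$ by a path of old length at most $C_s$. Take $\Lambda_0$ large and $\gamma'$ small. Replacing the part of $P$ between $p$ and $p'$ by this path shows that the shift lowers $\dd_n(K_1,K_2)$ by at least $c_1/2$.

Consider instead a path that meets $\{\varphi>0\}$ only inside $B_{10s}(p)\cup B_{10s}(p')$. Its new length is at least its old length outside these two balls. Apply (R5) around $p$ and $p'$ at a depth $i$ with $2^{j-i}\asymp s$. Since $w_i\le Cs^{1/2}$ at these two points, the new length is at least the old distance minus $Cs^{1/4}$. We chose $s$ first, so we may assume that $Cs^{1/4}<c_1/2$.

Hence every new geodesic $P'$ visits a point $x_0\in\{\varphi>0\}$ outside these two balls. Then $\chi=1$ on $B_s(x_0)$. On that ball, the shifted fields at the two levels are $h_{j+L,n}+\psi$ and $h_{j+L,m}+\psi$, with the same function
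\[
\psi=h_j+H-(2H+\Lambda_0)\varphi+O(\gamma').
\]
We have $N2^{-L}=L^{-2}$ and $H=O(L)$. So for small $\gamma'$ and large $L$, the function $e^{\xi\psi}$ is constant up to a factor $1+\gamma$ on the ball of radius $2C_1N2^{-L}$ around $x_0$.

Now take $2^{-j-L}$ as the unit of Euclidean length. By (G3) and (R5), $P'$ has cheap points $x$ near $x_0$, and $y$ near its next exit from $B_N(x_0)$, at which the rescaled $U_0$ is at most $N^{1/10}$. By \eqref{eq:pi}, the points $\pi x$ and $\pi y$ satisfy the hypothesis of Lemma~\ref{lem:homog} at level $m$. Applying (G3) at both levels gives, for the shifted field,
\[
\widehat\dd_m(x,y)\le(1+\gamma)^5\kappa_*\dd_n(x,y),\qquad\dd_n(x,y)\ge c\,w_j(z).
\]
This proves \eqref{eq:deficit}. None of the constants depends on $j,k,K_1,K_2$.

\medskip\noindent\textbf{Step 3: counting.}
Let $Z_{n,m}=(\dd_n(K_1,K_2),\dd_m(K_1,K_2))$, and let $Z$ be its limit. Let $V,V'$ be bounded open subsets of $(0,\infty)^2$ with $\overline V\subset V'$. Put $\delta=2^{-k/5}$. Let $\mathcal E$ be the event that a geodesic $P$ lies well inside $\BB$, the conclusion of Step 1 holds, and the conclusion of Lemma~\ref{lem:reconnect} holds at both levels with $\lfloor k/2\rfloor-3$ in place of $k$.

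Consider $j\in S_k$, and $z\in\Z_j\cap\BB$ at distance at least $\delta$ from $K_1\cup K_2$. On $\mathcal E$, the shifts of Step 2 change each coordinate of $Z_{n,m}$ by a factor at most $1+C/k$. By (G4), their Cameron--Martin densities are bounded on $G_j(z)$. Therefore, for large $k$,
\begin{equation}\label{eq:CM}
\E\big[w_j(z);\ \mathcal E,\ G_j(z),\ P\cap B_{2^{-j}}(z)\ne\emptyset,\ Z_{n,m}\in V\big]\le C\,\E\big[w_j(z);\ G_j'(z),\ Z_{n,m}\in V'\big].
\end{equation}
We sum this over $z$ and $j$.

On the left, $w_j(z)\ge c\mu_P(B_{2^{-j}}(z))$ by (R5), and every point of $P$ has at least $k/10$ good depths in $S_k$. So the sum inside the expectation is at least $ck\,\dd_n(B_{2\delta}(K_1),B_{2\delta}(K_2))$.

On the right, split $\Z_j$ into boundedly many classes in which the balls $B_{5\cdot2^{-j}}(z)$ are disjoint. For each class, apply Lemma~\ref{lem:concat} along one geodesic, using \eqref{eq:deficit} on the marked subpaths. This gives
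\[
\sum_zw_j(z)\mathbf 1_{G_j'(z)}\le C\big(C_*\dd_n(K_1,K_2)-\dd_m(K_1,K_2)\big)+o(1).
\]
By \eqref{eq:deficit}, this sum is also at most $C\dd_n(K_1,K_2)$, so it is bounded on $\{Z_{n,m}\in V'\}$.

Let $n,m\to\infty$, then $k\to\infty$, then $\BB\uparrow\R^d$, and finally shrink $V'$ to $\overline V$. Writing $Z=(Z_1,Z_2)$, we obtain
\[
\E[Z_1;Z\in V]\le C\,\E[C_*Z_1-Z_2;Z\in\overline V].
\]
Since $V$ is arbitrary, $Z_2\le(C_*-1/C)Z_1$ almost surely. The constant $C$ does not depend on $(K_1,K_2)$. By continuity, $\wt\dd\le(C_*-1/C)\dd$ on all of $\mathcal K$, which contradicts the definition of $C_*$.
\end{proof}

\subsection{Proofs of the main theorems}\label{subsec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:equal}, $\wt\dd=C_*\dd$. The law of any subsequential limit of $L_n/a_n$ has full support in $(0,\infty)$. Indeed, a fixed Cameron--Martin shift can add to the field a function that is uniformly close to any given constant on $B_2$. So the quantiles of this law are unique. Both limits have $p_0$-quantile $1$, and hence $C_*=1$.

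The two sequences of levels were arbitrary, so $(\dd_n)$ is Cauchy in probability as a sequence of functions on $\mathcal K$. Uniqueness of the median shows that $\mathfrak a_n/a_n$ converges in $(0,\infty)$. The convergence statements now follow from Proposition~\ref{prop:tight}.

It remains to show that $D$ is determined by $h$. It is measurable with respect to the Gaussian space $\mathcal H_N$ spanned by $\{h_n:n\ge N\}$, for every $N$. These spaces decrease, so $D$ is measurable with respect to their intersection, up to null sets. Take the Fourier transform in $y$. An element of $\mathcal H_N$ has the form $c(\zeta,t)\widehat{\mathfrak K}(t\zeta)t^{(d-1)/2}$ on $\R^d\times(0,1)$, where $c$ does not depend on $t\in(2^{-N},1)$. Since $\widehat{\mathfrak K}$ vanishes only on a null set, an element of the intersection has $c=c(\zeta)$. Such elements belong to the Gaussian space of $h$.
\end{proof}

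\begin{proof}[Proof of Theorem~\ref{thm:exponent}]
Tightness follows from (R2)--(R4). Together with Lemma~\ref{lem:exponent}, it gives the second relation in \eqref{eq:exponents}.

For fixed $x\ne y$, we have $\max_{i\le n}|h_i(x)|=o(n)$ in probability, and likewise for $y$. By (R4), for every $\beta>0$ and with high probability,
\[
D_n(x,y)\le2^{\beta n+o(n)}\max_{i\le n}2^{-i}a_{n-i}=2^{\beta n+o(n)}\max\{a_n,2^{-n}\}.
\]
Applying (R2) at a fixed depth and at depth $n$ gives $D_n(x,y)\ge2^{-o(n)}\max\{a_n,2^{-n}\}$. Hence $Q=\max\{\wt Q,0\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geometry}]
The first claim follows from Proposition~\ref{prop:tight} by covering with balls. For the others, pass to a subsequence along which the convergence is almost sure. By Fatou's lemma, for each rational $\beta$ and each ball with integer radius, the regularity constants at depth $0$ are almost surely bounded along a further random subsequence.

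Call $x$ \emph{thin} if $\limsup h_i(x)/(i\log2)<\wt Q$. By \eqref{eq:scaling}, $U_0(x)$ is then bounded in $n$ for small $\beta$. So (R4) shows that any two thin points are at finite $D$-distance. Any limit of low points is thin, so thin points are dense, and in particular they are non-singular.

Conversely, fix $\gamma>0$. By (R2), Lemma~\ref{lem:regular}, Fatou's lemma and the Borel--Cantelli lemma, almost surely
\[
D(x,\partial B_{2^{-i}}(x))\ge2^{-(\xi\wt Q+\gamma)i}e^{\xi h_i(x)}\qquad\text{for all large $i$ and all }x\in\BB .
\]
This lower bound also applies to $D(x,y)$ for every $y$ with $|x-y|>2^{1-i}$. If the upper limit exceeds $\wt Q$ and $\gamma$ is small, the right side is unbounded, so $x$ is singular.

Now suppose that $D(x,y)<\infty$ for some $y\ne x$, and let $q$ be thin. There are paths of bounded $\dd_n$-length from $x_n\to x$ to $y_n\to y$. They contain cheap points at which $U_0$ is bounded. By (R4), $\dd_n(x_n,q)$ is bounded along a subsequence, so $D(x,q)<\infty$. Hence all non-singular points are at finite distance from one another.

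Finally, for such points $x,y$, take $\dd_n$-geodesics whose endpoints converge to $x,y$ and whose normalized lengths converge to $D(x,y)$. Parametrize them by length. They stay in a bounded set by Lemma~\ref{lem:lower}(i). They are equicontinuous in the Euclidean metric, because disjoint balls are at positive limiting distance. Any limit $P$ satisfies $D(P(s),P(t))\le t-s$ for $s\le t$, and is therefore a geodesic.
\end{proof}

\section{Open problems}

We end with three questions about the phase $\wt Q<0$.

\subsubsection*{Other approximations}

Our proof uses the exact independence of the white noise in disjoint regions, so it does not directly cover approximations by convolution.

\begin{prob}
When $\wt Q<0$, does every reasonable mollification of $h$ lead to the same metric? Is $D$ characterized by axioms like those of \cite{DGunique}?
\end{prob}

\subsubsection*{The borderline points}

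Theorem~\ref{thm:geometry} does not decide which points of thickness exactly $\wt Q$ are singular.

\begin{prob}
Find an integral test in terms of $(h_n(x))_{n\ge1}$ for a point $x$ to be non-singular.
\end{prob}

\subsubsection*{The limit $\xi\to\infty$}

Formally, this limit replaces the length of a path by the maximum of the field along it. It concerns percolation of thick points at the critical thickness.

\begin{prob}
For $d\ge3$, does $\min_P\max_Ph_n$, with $P$ ranging over crossings of an annulus, converge in law after centering?
\end{prob}

\end{document}
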